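\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[hmargin=1.4in,vmargin=1.25in]{geometry}
\usepackage{amssymb,amsmath,mathtools}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\tr}{\operatorname{tr}}

\title[Property F above dimension three]{Property F in dimension four,\\
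and the absence of universal braiding\\ in all higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\pagestyle{plain}

\begin{abstract}
We prove that mapping class groups act through virtually abelian groups in
every unitary topological quantum field theory of spacetime dimension at least
four. Only Atiyah's axioms are assumed. The theory need not be extended, and no
categorical description of its excitations is used. In dimension four we prove
that the partition function of every indecomposable unitary theory is that of
a twisted finite gauge theory, possibly with emergent fermions, and that all
mapping class group images are finite. Thus property F, which is an arithmetic
restriction in $2+1$ dimensions, holds unconditionally in $3+1$ dimensions.
Physically, $2+1$ is the only dimension in which braiding alone can be
universal for quantum computation.
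\end{abstract}

\maketitle

\section{Introduction}

Let $Z$ be a unitary topological quantum field theory (TQFT) on oriented
manifolds of spacetime dimension $d$, in the sense of Atiyah \cite{At}. For a
closed $(d-1)$-manifold $M$, write $\Gamma_Z(M)$ for the image of
\[
\rho_M:\pi_0\Diff^+(M)\longrightarrow U(Z(M)).
\]
These operators are the topologically protected gates of the theory, and they
include the braiding of its excitations. We say that $Z$ has \emph{property F}
if every $\Gamma_Z(M)$ is finite. The name comes from the case $d=3$, where a
braided fusion category is said to have property F if all its braid group
images are finite.

\begin{conjecture}[Naidu--Rowell {\cite{NR}}]
Property F holds for a braided fusion category exactly when its
Frobenius--Perron dimension is an integer.
\end{conjecture}

Li and Ruan \cite{LR}, and independently Asher, Berean-Dutcher, C\'ordova,
Parra-Martinez and Tuddenham \cite{ABCPT}, recently showed that a modular
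category with property F has integral dimension, that is, it is weakly
integral. The converse is known for weakly group-theoretical categories
\cite{GN,LR2}. At the other extreme, the Fibonacci theory has dense braid
images and is universal for quantum computation \cite{FLW}.

The question behind this work is which topological orders can compute by
braiding. It makes sense in every dimension. In $3+1$ dimensions loops can be
braided through one another \cite{KMRW,QW}, and for every $d\ge4$ the mapping
class group of a product $\Sigma\times F$ receives that of the surface
$\Sigma$. So the groups that act densely when $d=3$ are still present. We
answer the question in all these dimensions.

\begin{theorem}\label{thm:main}
Let $Z$ be a unitary TQFT of dimension $d\ge4$, and let $M$ be a closed
$(d-1)$-manifold. Then $\Gamma_Z(M)$ is virtually abelian. If $d$ is even, it
consists of monomial matrices in some orthonormal basis. If $d=4$, it is
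finite.
\end{theorem}

In particular, no encoded qubit in such a theory receives a dense set of gates.
The statement is false for $d=3$, and \emph{virtually abelian} cannot be
replaced by \emph{finite} for all $d$ (Remark~\ref{rem:sharp}).

The last assertion of the theorem follows from a classification. For a
connected $4$-manifold $W$, let $\Pi(W)$ be the fundamental group of its
oriented frame bundle, and let $z_W\in\Pi(W)$ be the class of a full rotation
in a fibre. Let $G$ be a finite group and $z\in G$ a central element with
$z^2=1$. A homomorphism $q:\Pi(W)\to G$ with $q(z_W)=z$ is a lift of the
structure group of $W$ to $(\operatorname{Spin}\times G)/\langle(-1,z)\rangle$.
We write $\Omega_4(G,z)$ for the bordism group of such structures.

\begin{theorem}\label{thm:gauge}
Let $Z$ be a unitary TQFT of dimension four with $\dim Z(S^3)=1$. There are a
pair $(G,z)$, a number $c>0$ and a homomorphism
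$\omega:\Omega_4(G,z)\to\mathbb C^\times$ such that
\begin{equation}\label{eq:gauge}
Z(W)=\frac{c^{\chi(W)/2}}{|G|}
\sum_{\substack{q:\Pi(W)\to G\\ q(z_W)=z}}\omega(W,q)
\end{equation}
for every closed connected $4$-manifold $W$.
\end{theorem}

Every unitary theory is a direct sum of theories with $\dim Z(S^3)=1$
\cite{Sa}. For $z=1$, formula~\eqref{eq:gauge} is a Dijkgraaf--Witten sum
\cite{DW} times an invertible factor. For $z\ne1$ the gauge group mixes with
rotations, and some of the charges are fermions.

The main step is the duality argument of Section~\ref{sec:duality}. It shows
that an operator commuting with everything supported in a region of $M$ is
itself supported in the complement. If $\dim M=2k+1$, then $M$ splits into
neighbourhoods of two $k$-dimensional complexes, and general position moves
either one into the other. Their operators therefore form a maximal abelian
algebra, which every diffeomorphism normalises. If $\dim M=2k$, we run the same
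argument one level up, on a space of operators. It requires an arc to have
dimension less than $k$, and this is what fails for surfaces.

Section~\ref{sec:prelim} collects the facts about general position and
supported operators that we need. Section~\ref{sec:duality} proves the duality
lemma and two lemmas for odd $d$, and Section~\ref{sec:main} deduces the first
two assertions of Theorem~\ref{thm:main}. Section~\ref{sec:four} proves
Theorem~\ref{thm:gauge} and the finiteness in dimension four. It ends with
consequences for extended excitations and for compactification.

\medskip
\noindent\textbf{Relation to earlier work and scope:}
That every $(3+1)$-dimensional topological order is a finite gauge theory was
proposed on physical grounds by Lan, Kong and Wen \cite{LKW,LW}. This
classification was established in a higher-categorical formulation of
topological order by Johnson-Freyd \cite{JF}; see also \cite{D+}. What is new
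in Theorem~\ref{thm:gauge} is that it follows from Atiyah's axioms and
unitarity alone. Its proof uses two ideas from elsewhere. The role of
$D^2\times S^2$ in the algebra $Z(S^1\times S^2)$ comes from Reutter's proof
that semisimple theories are stable diffeomorphism invariants \cite{Re,RS}. The
choice of a maximal idempotent, bounded by positivity, follows the treatment of
graph parameters by Freedman, Lov\'asz and Schrijver \cite{FLS}.

The duality lemma is a form of Haag duality, and is analogous to the cleaning
lemma for stabiliser codes \cite{BT}. Algebras of supported operators were used
in \cite{BrK,Be} to restrict locality-preserving gates. Those results concern
constant-depth circuits, and do not restrict braiding. We know of no earlier
restriction on the mapping class group images of general TQFTs with $d\ge5$.

We do not prove the remaining implication of the Naidu--Rowell conjecture, which
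belongs to $d=3$. We also do not decide whether the images are finite modulo
scalars when $d\ge5$ and $\dim Z(S^{d-1})=1$.

\section{Preliminaries}\label{sec:prelim}

All manifolds are smooth and oriented, and corners are rounded without comment.
A \emph{unitary TQFT} is a symmetric monoidal functor $Z$ from the
$d$-dimensional bordism category to finite-dimensional Hilbert spaces, with
unitary monoidal structure, such that $Z(\overline W)=Z(W)^*$. For an algebra
$\A$ of operators, $\A'$ denotes its commutant.

\subsection{General position}
To \emph{move} a subset of a manifold is to apply an isotopy with compact
support in the interior. A subset has \emph{dimension at most $j$} if it lies
in a countable union of smooth images of manifolds of dimension at most $j$.

\begin{lemma}\label{lem:gp}
Let $X$ be a manifold without boundary, and let $\G\subseteq X$ be an open set
whose complement has dimension at most $j$. Let $C\subseteq C_1$ be compact
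sets such that $C_1\setminus C$ has dimension less than $\dim X-j$. If $C$ can
be moved into $\G$, then so can $C_1$.
\end{lemma}

\begin{proof}
We may assume that $C\subseteq\G$. Choose compactly supported vector fields
$\xi_1,\dots,\xi_r$ that span the tangent space at each point of $C_1$, and let
$\psi_s$ be the time-one flow of $\sum s_i\xi_i$. For small $s$ we have
$\psi_s(C)\subseteq\G$, and $s\mapsto\psi_s(p)$ is a submersion for all $p$
near $C_1$. By Sard's theorem, $\psi_s(C_1\setminus C)$ misses $X\setminus\G$
for almost every small $s$.
\end{proof}

\subsection{Supported operators}\label{ssec:support}
Let $W:Y_0\to Y_1$ be a bordism and let $P\subset\inte W$ be a compact
submanifold of codimension zero. Then $W\setminus\inte P$ is a bordism
$\partial P\sqcup Y_0\to Y_1$. \emph{Inserting} a vector $v\in Z(\partial P)$
in $P$ gives the operator
\[
Z(W\setminus\inte P)(v\otimes-):Z(Y_0)\longrightarrow Z(Y_1).
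\]
It depends only on $v$ and on the isotopy class of the embedding of $P$.
Inserting $Z(P)$ gives $Z(W)$. Let $O_W(P)$ be the space of all these operators.
If $P\subset\inte P_1$, then inserting $v$ in $P$ is the same as inserting
$Z(P_1\setminus\inte P)v$ in $P_1$. Hence $O_W(P)\subseteq O_W(P_1)$.

For a compact set $C\subset\inte W$, let $O_W(C)$ be the intersection of the
spaces $O_W(P)$ over the neighbourhoods $P$ of $C$. By finite-dimensionality it
equals $O_W(P)$ for all sufficiently small $P$. Consequently,
\begin{equation}\label{eq:move}
O_W(C)\subseteq O_W(C_1)\quad
\text{if $C$ can be moved into every neighbourhood of $C_1$.}
\end{equation}
For a closed $(d-1)$-manifold $Y$ and a compact set $C\subseteq Y$, put
\[
\A(C)=O_{Y\times[-1,1]}(C\times\{0\})\subseteq\End Z(Y).
\]
If $U\subseteq Y$ is a compact submanifold of codimension zero, then $\A(U)$
consists of the insertions in the box $U\times[-\frac12,\frac12]$. Two stacked
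boxes fit inside one, and reflection in time preserves the box. Thus $\A(U)$,
and hence every $\A(C)$, is a unital $*$-algebra. Boxes over disjoint sets can
be slid past each other in time, so $\A(C)$ and $\A(C_1)$ commute when
$C\cap C_1=\emptyset$. Finally,
\[
\rho_Y(\varphi)\,\A(C)\,\rho_Y(\varphi)^{-1}=\A(\varphi(C)).
\]

\subsection{Splittings}\label{ssec:split}
A \emph{splitting} of a closed manifold $Y$ is a decomposition $Y=U\cup U'$
into compact submanifolds of codimension zero that meet along their common
boundary, together with compact \emph{spines} $K\subset\inte U$ and
$K'\subset\inte U'$. We require that every compact subset of $Y\setminus K'$
can be moved into every neighbourhood of $K$, and likewise with $K$ and $K'$
exchanged. By~\eqref{eq:move}, $\A(U)=\A(K)$, $\A(U')=\A(K')$, and
\begin{equation}\label{eq:off}
\A(C)\subseteq\A(K)\quad\text{if $C$ can be moved off $K'$.}
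\end{equation}

Suppose that $U$ is obtained from a tubular neighbourhood of a closed
submanifold $B$, possibly empty, by attaching handles of index at most $j$.
Then $U$ carries a gradient-like flow that points inwards along $\partial U$.
Its attractor $K$ is the union of $B$ and the descending manifolds of the
handles, so $K\setminus B$ has dimension at most $j$. If $U'$ is of the same
form, we join the flow on $U$ to the reverse of the flow on $U'$. The resulting
flow shows that the two attractors are spines. In particular, a handle
decomposition of a closed $n$-manifold gives, for each $j$, a splitting whose
spines have dimensions at most $j$ and $n-j-1$.

\section{The duality argument}\label{sec:duality}

Fix a unitary TQFT $Z$. The first lemma holds in every dimension.

\begin{lemma}[Duality]\label{lem:duality}
For a splitting of a closed $(d-1)$-manifold $Y$, we have $\A(K)'=\A(K')$.
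\end{lemma}

\begin{proof}
The spines are disjoint, so $\A(K')\subseteq\A(K)'$. For the converse, put
$P=U\times[-\frac12,\frac12]$ and $T=(Y\times[-1,1])\setminus\inte P$. Let
$a_i\in\A(U)$ be the insertions of an orthonormal basis of $Z(\partial P)$, and
define
\[
\Phi(x)=\sum_ia_i^*xa_i\qquad(x\in\End Z(Y)).
\]
We claim that $\Phi(x)\in\A(U')$ for every $x$.

The operator $\Phi(x)$ is the partial trace of $Z(T)^*xZ(T)$ over
$Z(\partial P)$. It is therefore computed by the manifold
$Q=T\cup_{\partial P}\overline T$, with $x\in Z(Y)\otimes Z(\overline Y)$ placed
on the two boundary components that come from $Y\times\{1\}$. Let $U_0$ be $U$
with a thin collar removed, and put
\[
T_0=\bigl(Y\times[-1,-\tfrac34]\bigr)\cup\bigl(U_0\times[-1,-\tfrac12]\bigr)
\subset T.
\]
In $Q$, the set $T_0$ is glued to its mirror image along
$U_0\times\{-\frac12\}$. Their union is a cylinder over $Y$ from which a box
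$P_1$ over $Y\setminus\inte U_0$ has been removed. The rest of $Q$ is attached
along $\partial P_1$ and contains both components that carry $x$. Together with
$x$ it defines a vector in $Z(\partial P_1)$, and $\Phi(x)$ is the insertion of
that vector. This proves the claim.

The identity is a linear combination of the $a_i$, so they have no common
kernel. Hence $\Phi(1)$ is an invertible element of $\A(U')$. If $x$ commutes
with $\A(U)$, then $\Phi(x)=\Phi(1)x$, and so
$x=\Phi(1)^{-1}\Phi(x)\in\A(U')$.
\end{proof}

\begin{corollary}\label{cor:masa}
If each spine of a splitting can be moved off itself, then $\A(K)$ is a maximal
abelian $*$-subalgebra of $\End Z(Y)$.
\end{corollary}

\begin{proof}
By~\eqref{eq:off} we have $\A(K)=\A(K')$, and the latter is $\A(K)'$.
\end{proof}

For the rest of this section let $d=2k+1$ with $k\ge2$, and let $M$ be a closed
$2k$-manifold. Choose a handle decomposition of $M$, and let $U$ be the union
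of the handles of index at most $k$. This gives a splitting with spines $K$ and
$K'$ of dimensions at most $k$ and $k-1$. Put
\[
N=U\times[-1,1],\qquad Y=\partial N.
\]
The $k$-handles of $N$ have the form $D^k\times D^{k+1}$. We call the spheres
$\{p\}\times S^k\subset Y$, for $p\in\inte D^k$, \emph{belt spheres}. Let
$D^k_\pm$ be the two halves of $D^k$ cut out by the sign of the first
coordinate $x_1$. Fix $p^\pm\in\inte D^k_\pm$, and let $B^\pm$ be the union of
the belt spheres over $p^\pm$, one in each $k$-handle.

\begin{lemma}[Belt splitting]\label{lem:belt}
There is a splitting $Y=V^+\cup V^-$ with spines $\Sigma^\pm\supseteq B^\pm$,
such that $\Sigma^\pm\setminus B^\pm$ has dimension at most $k-1$ and $V^\pm$
contains $D^k_\pm\times S^k$ in each $k$-handle. The algebra $\D=\A(\Sigma^+)$
is maximal abelian in $\End Z(Y)$.
\end{lemma}

\begin{proof}
Let $U_1$ be the union of the handles of $U$ of index less than $k$, and put
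$L=\partial U_1$. The manifold $Y_1=\partial(U_1\times[-1,1])$ is the union of
two copies $U_1^\pm$ of $U_1$ along $L$. We obtain $Y$ from $Y_1$ by surgery on
the attaching spheres $\alpha_i\cong S^{k-1}$, which lie in $L$.

In a bicollar of $L$, isotope each $\alpha_i$ to the graph of a small positive
multiple of $x_1$. It then meets $L$ transversely in its equator, and its
hemispheres $\alpha_i^\pm$ are disjoint boundary-parallel discs in $U_1^\pm$.
Take tubular neighbourhoods $\alpha_i\times D^{k+1}$ that meet $U_1^\pm$ in
$\alpha_i^\pm\times D^{k+1}$. Define $V^\pm$ by removing these from $U_1^\pm$
and gluing in a copy of $D^k_\pm\times S^k$ along each
$\alpha_i^\pm\times S^k$. Then $Y=V^+\cup V^-$.

Removing a boundary-parallel $(k-1)$-disc from a $2k$-manifold forms the
boundary connected sum with $S^k\times D^k$, where $S^k$ is the meridian of the
disc. Gluing in $D^k_\pm\times S^k$ only adds a collar, and this collar carries
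the meridian to a belt sphere. Thus $V^\pm$ is obtained from a tubular
neighbourhood of $B^\pm$ by attaching the handles of $U_1$ and some
$1$-handles. All of these have index at most $k-1$, and
\S\ref{ssec:split} provides the spines.

The set $B^+$ can be moved to $B^-$, which misses $\Sigma^+$. Since
$(k-1)+k<2k$, Lemma~\ref{lem:gp} moves all of $\Sigma^+$ off $\Sigma^+$. The
same holds for $\Sigma^-$, so Corollary~\ref{cor:masa} applies.
\end{proof}

The eigenlines of $\D$ will give a finite set of lines of operators on $Z(M)$.
The next lemma is what makes this set invariant under diffeomorphisms.

\begin{lemma}[Intertwining]\label{lem:intertwine}
Let $\varphi\in\Diff^+(M)$ satisfy $\varphi(U)\subset\inte U$. Define
$f:N\to\inte N$ by $f(p,t)=(\varphi(p),t/2)$, and regard
$X=N\setminus\inte f(N)$ as a bordism from $Y$ to $Y$, with incoming boundary
$f(Y)$. Then
\[
\D\,Z(X)\subseteq Z(X)\,\D.
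\]
\end{lemma}

\begin{proof}
Let $\Sigma_{\rm in}$ and $\Sigma_{\rm out}$ be copies of $\Sigma^+$ in the
collars of the incoming and outgoing boundaries of $X$. Then
$Z(X)\D=O_X(\Sigma_{\rm in})$ and $\D Z(X)=O_X(\Sigma_{\rm out})$.
By~\eqref{eq:move}, it suffices to move $\Sigma_{\rm out}$ into an arbitrary
neighbourhood of $\Sigma_{\rm in}$.

Let $\xi$ be the gradient-like field on $M$ that defines the splitting, and put
$\eta=\xi-t\,\partial_t$ on $M\times\R$. Round the corners of $N$ transversely
to $\eta$. Every point outside $K'\times\R$ flows into $N$, so
$(M\setminus K')\times\R$ is $N$ with an open collar attached. Adding a collar
does not change $Z(X)$, so we may use isotopies with compact support in
\[
X^\circ=\bigl((M\setminus K')\times\R\bigr)\setminus f(N).
\]

\smallskip\noindent\emph{An open set that can be pushed inwards.}
Extend $f$ to $M\times\R$ by the same formula. Let $\G\subseteq X^\circ$ be the
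set of points whose forward trajectory under $f_*\eta$ reaches $f(Y)$ without
meeting $K'\times\R$, and does so at a point outside $f(\Sigma^-)$. This set is
open. A point of its complement lies in $\varphi(K')\times\R$, or on a
trajectory through $K'\times\R$, or on a trajectory through $f(\Sigma^-)$.
Hence the complement has dimension at most $k+1$.

Let $C\subset\G$ be compact. The trajectories from $C$ to $f(Y)$ form a compact
set that misses $K'\times\R$. Cutting off $f_*\eta$ away from this set and near
$f(Y)$, we move $C$ into the incoming collar, over a compact subset of
$Y\setminus\Sigma^-$. From there it can be moved into any neighbourhood of
$\Sigma_{\rm in}$. It therefore remains to move $\Sigma_{\rm out}$ into $\G$.

\smallskip\noindent\emph{Moving the belt spheres.}
Let $\Delta\subset N$ be the union of the discs $\{p^+\}\times D^{k+1}$, so that
$\partial\Delta=B^+$. We isotope $\Delta$ relative to its boundary. Since
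$(k+1)+(k-1)<2k+1$, it can be pushed off the handles of $f(N)$ of index less
than $k$. Make it transverse to the cores of the $k$-handles of $f(N)$,
straighten it near these cores, and expand radially. Then $\Delta\cap f(N)$ is
a finite union of discs $f(\{p\}\times D^{k+1})$. Sliding these discs along the
handles, we arrange that each $p$ lies in $\inte D^k_+$.

Now $\Delta\cap X$ is a union of $(k+1)$-discs with holes, and the boundaries of
the holes lie in $f(V^+)$. Let $C$ be the union of spheres in $\Delta\cap X$
parallel and close to these boundaries. Then $C\subset\G$. In each component of
$\Delta\cap X$, join these spheres by a tree, or choose a point if there are no
holes. Call the resulting set $C_1$. The copy of $B^+$ in $\Sigma_{\rm out}$ can
be isotoped inside $\Delta\cap X$ into every neighbourhood of $C_1$, and this
isotopy extends to $X^\circ$.

Since $k\ge2$, we have $1+(k+1)<2k+1$. By Lemma~\ref{lem:gp}, the set $C_1$ can
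be moved into $\G$. So can a neighbourhood of $C_1$, and therefore so can the
copy of $B^+$. The rest of $\Sigma_{\rm out}$ has dimension at most $k-1$, and a
second application of Lemma~\ref{lem:gp} moves all of $\Sigma_{\rm out}$ into
$\G$.
\end{proof}

\section{Proof of the main result}\label{sec:main}

\begin{proposition}\label{prop:even}
If $d$ is even, then $\Gamma_Z(M)$ is monomial in some orthonormal basis of
$Z(M)$. In particular, it is virtually abelian.
\end{proposition}

\begin{proof}
Write $\dim M=2k+1$, and choose a splitting whose spines $K$ and $K'$ both have
dimension at most $k$. By Lemma~\ref{lem:gp}, any compact set of dimension at
most $k$ can be moved off either spine. Corollary~\ref{cor:masa} shows that
$\A(K)$ is maximal abelian. For $\varphi\in\Diff^+(M)$, \eqref{eq:off} gives
$\A(\varphi(K))\subseteq\A(K)$, and the two algebras have the same dimension.
Thus $\rho_M(\varphi)$ normalises $\A(K)$ and permutes its minimal projections,
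which have rank one. The kernel of this permutation action is diagonal.
\end{proof}

\begin{proposition}\label{prop:odd}
If $d\ge5$ is odd, then $\Gamma_Z(M)$ is virtually abelian.
\end{proposition}

\begin{proof}
We use the notation of Section~\ref{sec:duality}. Put $\B=\A(U)$. Insertion in
$N\subset M\times\R$ is a surjective linear map $\pi:Z(Y)\to\B$. By
Lemma~\ref{lem:belt}, the space $Z(Y)$ is the direct sum of the joint
eigenlines of $\D$, and every joint eigenvector lies on one of them. Let
$\mathcal L$ be the set of their nonzero images under $\pi$. This is a finite
set of lines that spans $\B$.

Let $\varphi\in\Diff^+(M)$. Since $k+(k-1)<2k$, the set $\varphi(K)$ can be
moved off $K'$. After an isotopy we may therefore assume that
$\varphi(U)\subset\inte U$. With $f$ and $X$ as in Lemma~\ref{lem:intertwine},
the conjugate of $\pi(v)$ by $\rho_M(\varphi)$ is the insertion of $v$ in
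$f(N)$. That is,
\[
\rho_M(\varphi)\,\pi(v)\,\rho_M(\varphi)^{-1}=\pi(Z(X)v).
\]
Suppose that $v$ is a joint eigenvector of $\D$. For $a\in\D$,
Lemma~\ref{lem:intertwine} gives $a_1\in\D$ with $aZ(X)v=Z(X)a_1v$, and this is
a multiple of $Z(X)v$. So $Z(X)v$ is again a joint eigenvector, or zero. It
follows that conjugation by $\Gamma_Z(M)$ permutes $\mathcal L$.

Let $\Gamma_0$ be the subgroup of finite index that fixes every line in
$\mathcal L$. Its elements act on $\B$ by commuting linear maps, so its
commutators lie in $\B'$. By Lemma~\ref{lem:duality}, $\B'=\A(K')$, and this
algebra is commutative because $K'$ can be moved off itself. Hence $\Gamma_0$
is solvable. Its closure is a compact solvable Lie group, whose identity
component is a torus of finite index. Thus $\Gamma_Z(M)$ is virtually abelian.
\end{proof}

These two propositions prove the first two assertions of
Theorem~\ref{thm:main}. The third is Corollary~\ref{cor:finite} below.

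\begin{remark}\label{rem:sharp}
The images need not be finite when $d=8$. The bordism invariant
$\exp(i\theta\,p_1^2[W])$ is the partition function of an invertible unitary
theory \cite{Yo}. Every oriented bordism class of signature zero contains a
mapping torus \cite{Ne}. The class
$[\mathbb{CP}^4]-[\mathbb{CP}^2\times\mathbb{CP}^2]$ has signature zero and
$p_1^2=7$. So some mapping class acts by $e^{7i\theta}$, which has infinite
order when $\theta/2\pi$ is irrational.
\end{remark}

\section{Dimension four and consequences}\label{sec:four}

Until the end of the proof of Theorem~\ref{thm:gauge}, let $Z$ be a unitary TQFT
of dimension four with $\dim Z(S^3)=1$. The vector $Z(D^4)$ is the unit of the
algebra $Z(S^3)$, so $Z(S^4)=\|Z(D^4)\|^2>0$. Also $Z(S^1\times S^3)=1$.
Connected sum with a closed connected manifold $W$ multiplies the value of any
connected bordism by $Z(W)/Z(S^4)$, with or without insertions. We write $z$
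for each of the rotation classes $z_W$.

Let $H_m$ be the boundary connected sum of $m$ copies of $S^1\times D^3$. A
parallelisation identifies $\Pi_m=\Pi(H_m)$ with $F_m\times\langle z\rangle$,
where $F_m$ is free on $t=(t_1,\dots,t_m)$. We choose it so that, for each
summand $S^1\times D^3$, the generator becomes trivial in $\Pi(D^2\times S^2)$
when pushed to the common boundary $S^1\times S^2$.

Let $E$ be a connected $4$-manifold. An orientation-preserving embedding
$H_m\to\inte E$ sends $t$ to a tuple $g\in\Pi(E)^m$, defined up to simultaneous
conjugation. Every tuple occurs, and its conjugacy class determines the
embedding up to isotopy. For several disjoint handlebodies, the conjugacy
classes of the individual tuples determine the isotopy class. Indeed, the
$0$-handles are controlled by the disc theorem, one-parameter families of arcs
in dimension four are generically embedded and disjoint, and their framings are
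recorded by $\pi_1SO(3)\cong\pi_1SO(4)$. We may therefore insert a vector of
\[
\A_m=Z(\partial H_m)
\]
\emph{along a tuple} $g$.

Inserting two vectors along $t$ in $H_m$ defines a product on $\A_m$. By the
preceding paragraph it is commutative and associative, with unit $Z(H_m)$. For a
tuple $w\in\Pi_m^l$, insertion along $w$ is a unital algebra homomorphism
$w_*:\A_l\to\A_m$. In any $E$, inserting $a$ and $b$ along $g$ is the same as
inserting $ab$ along $g$. Inserting $a$ along the tuple of words $w(g)$ is the
same as inserting $w_*a$ along $g$.

Multiplication by an element of $\A_m$ is insertion in a collar of
$\partial H_m$, along a graph in $\partial H_m$ that represents $t$. By
\S\ref{ssec:support}, the multiplication operators form a commutative
$*$-algebra. So $\A_m$ is semisimple, and its idempotents act as orthogonal
projections. Let $X_m$ be its finite set of characters, and let $e_x$ be the
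minimal idempotent belonging to $x\in X_m$. Define $\mu_m(a)=\langle 1,a\rangle$.
This is the value of the double $\#^m(S^1\times S^3)$ of $H_m$ with $a$ inserted
along $t$. For a nonzero idempotent $a$ we have $\mu_m(a)=\|a\|^2>0$.

Put $\Lambda=Z(D^2\times S^2)\in\A_1$. Inserting $\Lambda$ along
$\gamma\in\Pi(E)$ is surgery on a framed circle. We call the resulting manifold
$E_\gamma$. The group $\Pi(E_\gamma)$ is the quotient of $\Pi(E)$ by the normal
closure of $\gamma$, and $\chi(E_\gamma)=\chi(E)+2$. If $\gamma=1$, then
$E_\gamma=E\#(S^2\times S^2)$, so the surgery multiplies the value by
\[
c=Z(S^2\times S^2)/Z(S^4).
\]
Here $Z(S^2\times S^2)=\|\Lambda\|^2$, and $\Lambda\ne0$ because
$D^2\times S^2$ and $S^1\times D^3$ glue to $S^4$. Hence $c>0$. A second
surgery along the same element is a surgery along $1$, so $e=\Lambda/c$ is an
idempotent. If $\partial E=\partial H_m$, then the boundary collar gives a
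homomorphism $\Pi_m\to\Pi(E)$, and
\begin{equation}\label{eq:surgery}
Z(E_w)=c\,(w_*e)\,Z(E)\qquad(w\in\Pi_m).
\end{equation}
For $x\in X_m$ define
\[
R_x=\{w\in\Pi_m:x(w_*e)=1\}.
\]
For all other $w$ we have $x(w_*e)=0$. One should think of $R_x$ as the set of
loops with trivial holonomy.

\begin{lemma}[Holonomy]\label{lem:holonomy}
Let $x\in X_m$.
\begin{enumerate}
\item If $E$ is compact and connected, $\partial E=\partial H_m$ and
$x(Z(E))\ne0$, then the kernel of $\Pi_m\to\Pi(E)$ is contained in $R_x$.
\item The set $R_x$ is a normal subgroup of index at most $c/Z(S^4)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $w$ is trivial in $\Pi(E)$, then $Z(E_w)=cZ(E)$. Comparing
with~\eqref{eq:surgery} and applying $x$ gives (1). In particular $1\in R_x$.

Let $w_1,w_2\in R_x$, and let $E$ be the result of surgery on $H_m$ along both.
Then $x(Z(E))=c^2\ne0$. By (1), the normal closure of $w_1$ and $w_2$ lies in
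$R_x$. So $R_x$ is a normal subgroup.

Let $\iota:\A_m\to\A_{m+l}$ be insertion along the first $m$ generators. We say
that $y\in X_{m+l}$ \emph{lies over} $x$ if $y\circ\iota=x$. In that case
$R_y\cap\Pi_m=R_x$. Take $l=1$, and for $w\in\Pi_m$ consider the idempotent
\[
a_w=\iota(e_x)\cdot(t_{m+1}w^{-1})_*e\in\A_{m+1}.
\]
If a character $y$ is nonzero on both $a_w$ and $a_{w'}$, then it lies over $x$
and $w'w^{-1}\in R_y\cap\Pi_m=R_x$. So different cosets of $R_x$ give
orthogonal idempotents, all dominated by $\iota(e_x)$.

The loop $t_{m+1}w^{-1}$ runs once over the last summand of
$\#^{m+1}(S^1\times S^3)$, and surgery along it cancels that summand. Therefore
$\mu_{m+1}(a_w)=\mu_m(e_x)/c$. The connected sum formula gives
$\mu_{m+1}(\iota(e_x))=\mu_m(e_x)/Z(S^4)$. Since $\mu_m(e_x)>0$, and
$\mu_{m+1}$ is nonnegative on idempotents, there are at most $c/Z(S^4)$ cosets.
\end{proof}

The bound does not depend on $m$. We fix $m$ and $x\in X_m$ for which
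\[
G=\Pi_m/R_x
\]
has the largest possible order. Let $p:\Pi_m\to G$ be the quotient map, and
write $z$ also for $p(z)$.

\begin{proposition}\label{prop:omega}
There is a homomorphism $\omega:\Omega_4(G,z)\to\mathbb C^\times$ with the
following property. Let $W$ be closed and connected, and let $q:\Pi(W)\to G$
preserve $z$. Suppose that $E$ is obtained from $H_m\#W$ by $l$ surgeries along
elements of the kernel of $p*q:\Pi(H_m\#W)\to G$, and that $\Pi_m\to\Pi(E)$ is
surjective. Then
\[
x(Z(E))=c^{\,\chi(W)/2-1+l}\,\omega(W,q).
\]
\end{proposition}

\begin{proof}
Consider pairs $(E,q)$, where $E$ is compact and connected with
$\partial E=\partial H_m$, and $q:\Pi(E)\to G$ extends $p$. Call a surgery
\emph{admissible} if it is along an element of $\ker q$. The map $q$ then
descends to the new manifold. Call $E$ \emph{tight} if $\Pi_m\to\Pi(E)$ is
surjective. Since $p$ is surjective and $\Pi(E)$ is finitely generated,
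finitely many admissible surgeries turn any $E$ into a tight manifold $E'$.
Define
\[
I(E,q)=c^{(\chi(H_m)-\chi(E'))/2}\,x(Z(E')).
\]
An admissible surgery on a tight manifold is along the image of an element of
$R_x$. By~\eqref{eq:surgery} it multiplies $x(Z(E'))$ by $c$, and so it does not
change the right-hand side. Any two choices of $E'$ have a common further
surgery, obtained by performing both sets of surgeries on disjoint circles.
Thus $I$ is well defined and invariant under admissible surgeries.

Next, $I$ is invariant under bordism relative to the boundary. Let $Q$ be a
connected bordism over which the homomorphisms to $G$ extend. Choose an ordered
handle decomposition of $Q$ without handles of index $0$ or $5$. A $2$-handle
performs a surgery along an element that becomes trivial in $\Pi(Q)$, so this
surgery is admissible. A $1$-handle forms the connected sum with
$S^1\times S^3$. Since $p$ is surjective, some loop that runs once over the new
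handle lies in the kernel of the map to $G$. Surgery along that loop is
admissible and cancels the handle. The handles of index $3$ and $4$ are treated
by turning $Q$ upside down.

Put $\omega(W,q)=I(H_m\#W,\,p*q)$. The manifold $H_m\#W$ is bordant to
$H_m\sqcup W$ relative to its boundary, so $\omega$ depends only on the class of
$(W,q)$ in $\Omega_4(G,z)$. The stated formula follows from
$\chi(E)=\chi(H_m)+\chi(W)-2+2l$.

Finally, let $E_1$ and $E_2$ be tight manifolds obtained from $H_m\#W_1$ and
$H_m\#W_2$ by admissible surgeries. In $H_m$, replace two parallel copies of
$H_m$ by $E_1$ and $E_2$. The result is tight, it is obtained from
$H_m\#W_1\#W_2$ by the same surgeries, and its vector is the product
$Z(E_1)Z(E_2)$. Since $x$ is a character, $\omega$ is multiplicative under
connected sum. Also $\omega(S^4)=1$. Hence $\omega$ is a homomorphism to
$\mathbb C^\times$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauge}]
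Let $g=(g_1,\dots,g_l)$ generate $\Pi(W)$. If $y\in X_{m+l}$ lies over $x$,
then $G$ embeds in $\Pi_{m+l}/R_y$. By maximality this embedding is an
isomorphism. So there is exactly one $w\in G^l$ such that
$t_{m+i}w_i^{-1}\in R_y$ for all $i$, where we use fixed representatives in
$\Pi_m$ for the elements of $G$. This says that
\[
\iota(e_x)=\sum_{w\in G^l}\iota(e_x)\prod_{i=1}^l(t_{m+i}w_i^{-1})_*e
\qquad\text{in }\A_{m+l}.
\]
Insert both sides along $(t,g)$ in $H_m\#W$, and apply $x$ to the resulting
vector of $\A_m$. The factor $\iota(e_x)$ multiplies that vector by $e_x$, so it
has no effect on the value of $x$. We obtain
\begin{equation}\label{eq:sum}
\frac{Z(W)}{Z(S^4)}=c^{-l}\sum_{w\in G^l}x(Z(E^w)),
\end{equation}
where $E^w$ is the result of surgery on $H_m\#W$ along the elements
$g_iw_i^{-1}$.

Suppose that $g_i\mapsto w_i$, $z\mapsto z$ does not extend to a homomorphism
$\Pi(W)\to G$. Then some relation of $\Pi(W)$ gives an element of
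$\Pi_m\setminus R_x$ that is trivial in $\Pi(E^w)$. By
Lemma~\ref{lem:holonomy}(1), the corresponding term of~\eqref{eq:sum} vanishes.
If the assignment extends to a homomorphism $q$, then
Proposition~\ref{prop:omega} applies to $E^w$. Therefore
\[
Z(W)=\frac{Z(S^4)}{c}\,c^{\chi(W)/2}\sum_q\omega(W,q).
\]
For $W=S^1\times S^3$ there are $|G|$ homomorphisms $q$, and each of them
extends over $S^1\times D^4$. Hence $1=|G|\,Z(S^4)/c$, which
gives~\eqref{eq:gauge}.
\end{proof}

\begin{corollary}\label{cor:finite}
Every unitary TQFT of dimension four has property F.
\end{corollary}

\begin{proof}
A subgroup of finite index preserves each component of $M$, so we may assume
that $M$ is connected. By the direct sum decomposition \cite{Sa}, we may also
assume that $\dim Z(S^3)=1$.

The classifying space of $(\operatorname{Spin}\times G)/\langle(-1,z)\rangle$
fibres over $BSO$ with fibre $BG$. It has finite type and the rational homology
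of $BSO$. So $\Omega_4(G,z)$ is finitely generated of rank one, and the classes
of signature zero form a finite subgroup.

The trace of $\rho_M(\varphi)$ is the value of $Z$ on the mapping torus of
$\varphi$. This manifold has Euler characteristic zero and, by Novikov
additivity, signature zero. If $\pi_1(M)$ has $r$ generators, then the sum
in~\eqref{eq:gauge} has at most $|G|^{r+1}$ terms, and each term lies in a fixed
finite set. Thus the elements of $\Gamma_Z(M)$ have only finitely many traces.
Choose a basis $h_1,\dots,h_s\in\Gamma_Z(M)$ of the linear span of this group.
An element $h$ is determined by the numbers $\tr(h_i^{-1}h)$, since these are
its Hilbert--Schmidt inner products with the basis. Hence $\Gamma_Z(M)$ is
finite.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}. We now pass from closed
manifolds to excitations. Let $E$ be a compact $(d-1)$-manifold, such as the
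complement of a collection of particles, loops or membranes. Their braiding is
implemented by the group $\pi_0\Diff(E,\partial E)$. A theory that extends to
manifolds with boundary assigns a unitary representation $V(E,a)$ of this group
to each boundary label $a$. Its gluing formula for the double is
\begin{equation}\label{eq:glue}
Z(E\cup_\partial\overline E)\cong\bigoplus_aV(E,a)\otimes V(E,a)^*,
\end{equation}
where a diffeomorphism of $E$, extended by the identity, acts on the first
factors.

\begin{corollary}\label{cor:universal}
Let $Z$ be a unitary TQFT of dimension $d\ge4$. Let $V$ be a state space $Z(M)$,
or a space $V(E,a)$ that occurs in a decomposition~\eqref{eq:glue}. The mapping
class group acts on $V$ through a virtually abelian group, which is finite if
$d=4$. For no subspace $L\subseteq V$ of dimension at least two do its elements
approximate all unitaries of $L$ up to phase.
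\end{corollary}

\begin{proof}
The first assertion follows from Theorem~\ref{thm:main}, applied in the second
case to the double of $E$. The closure of the image is therefore a compact Lie
group with abelian identity component. A unitary of $L$ that can be
approximated up to phase comes from the stabiliser of $L$ in this closure. That
stabiliser also has abelian identity component, so it does not map onto
$PU(L)$.
\end{proof}

Finally, the theorem restricts the $(2+1)$-dimensional theories that can be
obtained by compactification. For every $d\ge4$ and every closed
$(d-3)$-manifold $F$, the mapping class group of a surface $\Sigma$ acts on
$Z(\Sigma\times F)$ through a virtually abelian group. In dimension four we
recover the arithmetic condition of Naidu and Rowell.

\begin{corollary}\label{cor:compact}
Let $Z$ be a unitary TQFT of dimension four, and let $\C$ be a modular
category. Suppose that, for every closed surface $\Sigma$, the projective
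Reshetikhin--Turaev representation of $\C$ occurs in $Z(\Sigma\times S^1)$. Then
$\C$ has property F and is weakly integral.
\end{corollary}

\begin{proof}
By Corollary~\ref{cor:finite}, these projective representations have finite
image. Apply the gluing formula for $\C$ \cite[Chapter~5]{BK} to the double of
a disc with $n$ holes. It shows that the pure braid group has finite projective
image on $\Hom(Y,X_1\otimes\dots\otimes X_n)$ for all simple objects
$Y,X_1,\dots,X_n$. Its standard generators act with finite order, by Vafa's
theorem \cite[Corollary~8.18.2]{EGNO}. So the determinant takes finitely many
values, and the linear image is finite too. The pure braid group has finite
index in the braid group, and every object is a sum of simple ones. Hence $\C$
has property F. It is weakly integral because every modular category with
property F is \cite[Theorem~1.1]{ABCPT}, \cite{LR}.
\end{proof}

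\end{document}
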